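# Degenerations of configurations and abelian schemes over the space of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study abelian schemes over the space $\mathrm{Poly}_n$ of monic square-free complex polynomials of degree $n\ge 46$. Up to a dimension of order $2^{n/2}/\sqrt n$, we prove that every non-isotrivial isotypic one comes from the Jacobians of the curves $y^N=f(x)$. A Clifford algebra construction shows that the exponent $n/2$ is optimal. In the same range, we describe the simple factors of an arbitrary abelian scheme. The proof combines the combinatorics of systems of arcs with degenerations in which a cluster of roots collapses.

## 1. Introduction

Let $f\in \mathrm{Poly}_n$ and $N\ge2$. Let $J_N(f)$ be the part of the Jacobian of
$$y^N=f(x)$$
on which the covering group acts by faithful characters. As $f$ varies, we obtain an abelian scheme $J_N$ over $\mathrm{Poly}_n$. For $N=2$, this is the family of hyperelliptic Jacobians.

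In 2021, Farb [Fa1] showed that for $g\geq 3$ the period map is the only non-constant holomorphic map $\mathcal M_g\to\mathcal A_h$ with $h\le g$. He then asked, for other moduli spaces, in which ways an abelian variety can be attached holomorphically to their points [Fa2, §4]. Morris [Mo] extended the classification for $\mathcal M_g$ to $h\le 2g-1$. He also records McMullen's question whether all such maps come from covering constructions.

For $\mathrm{Poly}_n$, Huxford and Schillewaert [HS] classified the families of elliptic curves. Chen and Salter [CS] classified the families of curves of genus at most $n-2$ for $n\geq 26$, and maps $\mathrm{Poly}_n\to\mathrm{Poly}_m$ are treated in [DHMS]. The irreducible representations of the braid group $B_n$ were classified up to dimension $n+1$ by Formanek and Sysoeva [Fo], [Sy2], [Sy3]. This controls the monodromy of an abelian scheme only up to relative dimension $(n+1)/2$.

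Here we treat Farb's question for $\mathrm{Poly}_n$ in an exponential range. Call an abelian scheme *isotypic* if its geometric generic fibre is isogenous to a power of a simple abelian variety. Put
$$L=\lfloor n/2\rfloor,\qquad j_n=\lfloor (L-1)/2\rfloor .$$
Let $n\geq 46$, and let $A$ be a non-isotrivial isotypic abelian scheme whose relative dimension $h$ satisfies
$$2h<\binom{L}{j_n}. \tag{1.1}$$
We prove that over a finite étale cover, $A$ is isogenous to a power of some $J_N$, apart from an explicit twist which is possible only for $N\ge n$ (Theorem 6.1). The right side of (1.1) has order $2^{n/2}/\sqrt n$, and the statement fails for some $h<n2^{L+1}$. The hyperelliptic moduli space is covered as well (Corollary 6.2).

Without the isotypic hypothesis, each simple factor either depends on few roots or arises from a single Euler integral (Theorem 6.3). In the second case we show that it is a factor of the Jacobian of a covering of $\mathbb P^1$, provided a certain root of unity has order at most $n/2$. We do not decide whether this proviso is needed.

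The argument uses a notion of degree modelled on that of polynomial functors (see [So]). The cutting of arcs in §3.1 is in the spirit of Bigelow's forks [Bi], and the study of $\operatorname{Im}(\sigma_1-1)\cap\operatorname{Im}(\sigma_2-1)$ goes back to Sysoeva [Sy1]. Lemma 4.2 is a form of Satake's restriction on tensor products in weight one [Sa]. The degeneration used there is worked out for triple coverings in [MT, §4].

Section 2 collects the known results that we use. In Section 3, we show how to lower the degree of a representation by fixing roots. In Section 4, degenerations bring the degree down to at most one. Section 5 analyses degree one, and Section 6 contains the main theorems. The example showing optimality is in Section 7.

## 2. Results of Deligne, Schmid and McMullen

For an abelian scheme $\pi:A\to Y$ over a smooth connected quasi-projective complex variety, put $H(A)=R^1\pi_*\mathbb Q$. It determines $A$ up to isogeny as a variation of Hodge structure, and $A$ is isotrivial if and only if the monodromy is finite. We identify local systems with representations. *Conjugates* of a representation are taken under $\operatorname{Aut}(\mathbb C)$, and *unitary* refers to a positive definite form.

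**Theorem 2.1** ([D1, §4.2], [D2, 1.13]). *Let $H$ be a polarizable integral variation of Hodge structure on $Y$. Its monodromy representation is semisimple, and the identity component of its Zariski closure is a semisimple group. Every irreducible summand $W$ of $H_{\mathbb C}$ underlies a polarizable complex variation, unique up to shift. As variations, $H_{\mathbb C}=\bigoplus W\otimes M_W$ with constant Hodge structures $M_W$.*

Thus $W$ is unitary if and only if it has a single Hodge type. We shall use two further facts.

**(F1)** *If $H(A)_{\mathbb C}$ has no unitary summand, every map of local systems $H(A)\to H(A')$ preserves the Hodge structure.* Indeed, each $W$ has two types, which forces the type of its multiplicity space on both sides.

**(F2)** *Let $W$ be an irreducible subquotient of $H(A)_{\mathbb C}$ under a subgroup of $\pi_1(Y)$. If all conjugates of $W$ are unitary, then $W$ has finite image.* Indeed, the corresponding rational subquotient is unitary and has an invariant lattice.

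**Theorem 2.2** ([Sc, §6]). *Let $\varepsilon:\Omega\to\mathbb C$ be a smooth morphism with zero fibre $Y$, and let $A$ be an abelian scheme over $\Omega-Y$. The monodromy around $Y$ is quasi-unipotent, and the logarithm $\nu$ of its unipotent part satisfies $\nu^2=0$. If it is unipotent, consider the filtration $0\subset\operatorname{Im}\nu\subset\operatorname{Ker}\nu\subset\psi_\varepsilon H(A)$ of the nearby local system. Its graded pieces are polarizable variations on $Y$, of types $\{(0,0)\}$, $\{(1,0),(0,1)\}$ and $\{(1,1)\}$.*

The reduced Burau representation $\mathrm{Bur}_s(t)$ of $B_s$ has a basis $v_1,\dots,v_{s-1}$ with
$$\sigma_iv_i=-tv_i,\quad \sigma_{i+1}v_i=v_i+v_{i+1},\quad \sigma_iv_{i+1}=v_{i+1}+tv_i,\quad \sigma_lv_i=v_i\ \ (|l-i|\ge2). \tag{2.1}$$
The full twist acts by $t^s$. Let $t\ne1$ and $s\geq 3$. There is a unique irreducible quotient $\overline{\mathrm{Bur}}_s(t)$. It equals $\mathrm{Bur}_s(t)$ if $t^s\ne1$, and has dimension $s-2$ otherwise.

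**Theorem 2.3** ([Mc, §§3–5], see also [DM]). *Up to characters of finite order, the eigenspaces of $\mathbb Q(\zeta_N)$ on $H(J_N)_{\mathbb C}$ are the $\overline{\mathrm{Bur}}_n(t)$, where $t$ runs through the primitive $N$-th roots of unity. For $t=e^{2\pi i\theta}$ with $0<\theta<1$, the two Hodge numbers are $\lceil n\theta\rceil-1$ and $\lceil n(1-\theta)\rceil-1$.*

In particular,
$$\overline{\mathrm{Bur}}_s(t)\text{ is not unitary}\iff 1/s<\theta<1-1/s. \tag{2.2}$$

**Lemma 2.4.** *Let $s,s'\ge13$, and let $t,t'\neq1$ be roots of unity.*

1. *Some automorphism of $\mathbb C$ makes both $\overline{\mathrm{Bur}}_s(t)$ and $\overline{\mathrm{Bur}}_{s'}(t')$ non-unitary.*
2. *The restriction of $\overline{\mathrm{Bur}}_s(t)$ to a subgroup of finite index is irreducible and determines $t$.*

*Proof.* (1) The nonzero algebraic integer $(1-t)(1-t')$ has a conjugate of absolute value at least $1$. Both factors then have absolute value at least $1/2>2\sin(\pi/13)$, so (2.2) applies.

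(2) We may assume that the subgroup $\Gamma$ is normal. Suppose that there are several isotypic components for $\Gamma$. Then some $\sigma_i$ moves a vector $w\neq 0$ from one component to another. The vector $\sigma_i^2w=(1-t)\sigma_iw+tw$ then lies in no single component, which is absurd.

So the representation is $W\otimes M$, with $W$ irreducible for $\Gamma$ and $\sigma_1=a\otimes b$. If both factors have dimension at least $2$, then $a\otimes b-1$ cannot have rank one, as one sees by triangularizing $b$. If $\dim W=1$, the image is finite, contradicting (1). Hence $\dim M=1$.

Two such representations which agree on $\Gamma$ differ by a character of $B_s$. The eigenvalues $1,\dots,1,-t$ of $\sigma_1$ show that the character is trivial and that the parameters agree. ∎

## 3. Systems of arcs and the degree of a representation

We regard $B_n$ as the mapping class group of the plane with $n$ marked points. Divide these points into sets $K$ and $T$, and put $k=\#K$. Let $G_K\subset B_n$ be the subgroup fixing each point of $K$.

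A *$T$-arc* is an embedded arc joining two points of $T$ and meeting no other marked point. A *$T$-disc* $D$ is a disc all of whose marked points are interior and belong to $T$. Its braid group is denoted by $B_D$. A *system* is a tuple of disjoint $T$-arcs, taken up to isotopy. The group $G_K$ is transitive on systems of a given size.

Let $\sigma_\alpha$ be the half-twist about $\alpha$, and put $y_\alpha=\sigma_\alpha-1$. Two arcs are *adjacent* if they meet in exactly one point, which is a common end. In that case $\sigma_\alpha\sigma_\beta$ carries $\alpha$ to $\beta$. A *triangle* is an embedded triangle with vertices in $T$ and no other marked point. Its sides can be labelled so that $\alpha=\sigma_{\alpha'}(\alpha'')$, for any prescribed side $\alpha$.

**Definition 3.1.** For a finite-dimensional complex $G_K$-module $V$ and a system $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_r)$, put
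$$V(\boldsymbol\alpha)=y_{\alpha_1}\cdots y_{\alpha_r}V .$$
The *degree* of $V$ is the least $m$ such that $V(\boldsymbol\alpha)=0$ for systems of $m+1$ arcs. We use this notion only when $\#T\ge2m+2$.

Let $Q(\boldsymbol\alpha)$ be the group generated by the half-twists about $T$-arcs disjoint from $\boldsymbol\alpha$. If $V$ has degree $m$ and $\boldsymbol\alpha$ has $m$ arcs, then $Q(\boldsymbol\alpha)$ fixes $V(\boldsymbol\alpha)$ pointwise.

### 3.1. Straightening a system

Place the marked points at $1,\dots,n$, with $K=\{1,\dots,k\}$. The lines $\operatorname{Re}x=i+\frac12$ for $1\le i<n$ cut the plane into strips, each containing one marked point. A system is *reduced* if it meets only the strips of $K$ and the strips of its own ends.

**Lemma 3.2.** *Let $Z(\boldsymbol\alpha)\subset V$ be subspaces indexed by the systems of $r$ arcs, and let $Z$ be their sum. Assume the following.*

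*(a) Let an arc of $\boldsymbol\alpha$ be a side of a triangle disjoint from the other arcs, and let $\boldsymbol\alpha',\boldsymbol\alpha''$ be obtained by replacing this arc by the other two sides. Then $Z(\boldsymbol\alpha)\subset Z(\boldsymbol\alpha')+Z(\boldsymbol\alpha'')$.*

*Then $Z$ is spanned by the $Z(\boldsymbol\alpha)$ with $\boldsymbol\alpha$ reduced. Assume moreover that $Z$ is $G_K$-stable, that $\#T\ge3r+2$, and that*

*(b) $Q(\boldsymbol\alpha)$ fixes $Z(\boldsymbol\alpha)$ pointwise.*

*Then $Z$ has degree at most $r$.*

*Proof.* Suppose that $\boldsymbol\alpha$ meets the strip of a point $z\in T$ which is not an end. Draw a path inside this strip from $z$ until it first hits $\boldsymbol\alpha$. The hitting point cuts an arc into two halves, and each half crosses one of the lines. Each half followed by the path is a $T$-arc. These two arcs form a triangle with the original one, and both cross the lines less often. The first assertion follows from (a) by induction on the number of crossings.

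For the second assertion, put $\beta_b=[k+3b+1,k+3b+2]$ for $0\le b\le r$. Let $\boldsymbol\alpha$ be reduced, and divide its $2r$ ends into maximal runs of consecutive integers. The two ends of an arc lie in the same run, so each run has even length $2l$. Such a run meets at most $l$ of the $\beta_b$, since a run meeting $l+1$ of them has length at least $3l$.

Hence some $\beta_b$ contains no end of $\boldsymbol\alpha$. As $\boldsymbol\alpha$ is reduced, this $\beta_b$ is disjoint from $\boldsymbol\alpha$. By (b), the operator $y_{\beta_0}\cdots y_{\beta_r}$ kills $Z(\boldsymbol\alpha)$, and therefore kills $Z$. ∎

### 3.2. Tethers and pins

Let $F\subset T$ be the set of points which are not ends of a system $\boldsymbol\alpha$. A *tether* at an end $q$ is a $T$-arc from $q$ to a point of $F$ which meets $\boldsymbol\alpha$ only at $q$.

**Lemma 3.3.** *If $\#F\ge2$, then $Q(\boldsymbol\alpha)$ is transitive on the isotopy classes of tethers at $q$.*

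*Proof.* Let $\Sigma$ be the complement of $K\cup\boldsymbol\alpha$. The braid group $B_F(\Sigma)$ is transitive on tethers, since any tether can be shortened by pushing its free end. Moreover
$$B_F(\Sigma)/Q(\boldsymbol\alpha)=\pi_1(\mathrm{Sym}^{\#F}\Sigma)=H_1(\Sigma,\mathbb Z). \tag{3.1}$$
The stabilizer of a tether surjects onto this quotient, because a second point of $F$ can run through any homology class while avoiding the tether. ∎

For the rest of this section, $V$ has degree $m\ge1$ and $\#T\ge3m+1$. Take a system $\boldsymbol\alpha$ of $m-1$ arcs, and adjacent $T$-arcs $\gamma,\eta$ disjoint from it. Write
$$\sigma_1=\sigma_\gamma,\quad \sigma_2=\sigma_\eta,\quad y_i=\sigma_i-1,\quad X=V(\boldsymbol\alpha),\quad R_i=y_iX .$$
Thus $B_3=\langle\sigma_1,\sigma_2\rangle$ acts on $X$. All such configurations are conjugate under $G_K$.

**Definition 3.4.** A *pin* of $V$ is an element $\pi\in\mathbb C[B_3]$ such that $0\ne\pi X\subset R_1$ and $\sigma_2^2$ acts on $\pi X$ by a scalar.

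**Lemma 3.5.** *If $V$ has no pin, then $-1$ is not an eigenvalue of $\sigma_1$ on $R_1$, and*
$$\sigma_1\sigma_2v=y_2v\qquad(v\in R_1). \tag{3.2}$$

*Proof.* We first show that $R_1\cap R_2$ is stable under $\sigma_2^2$. Both $\gamma$ and $\sigma_2^{-2}\gamma$ are tethers for the system $(\eta,\boldsymbol\alpha)$ at the same end. By Lemma 3.3, some $g\in Q(\eta,\boldsymbol\alpha)$ satisfies $gR_1=\sigma_2^{-2}R_1$. For $w\in R_1\cap R_2$ we have $w=gw$, so $\sigma_2^2w\in R_1\cap R_2$.

Now put
$$\pi_0=(\sigma_1\sigma_2-y_2)y_1=(1+y_1\sigma_2)y_1 .$$
Since $\sigma_1\sigma_2R_1=R_2$, the two expressions give $\pi_0X\subset R_1\cap R_2$. If $\pi_0X\ne0$, multiplying $\pi_0$ on the left by a suitable polynomial in $\sigma_2^2$ yields a pin. This proves (3.2).

Suppose that $v\in R_1$ and $\sigma_1v=-v$. Then $v'=y_2v=\sigma_1\sigma_2v$ satisfies $\sigma_2v'=-v'$, so $\sigma_2^2v=v$. If such a $v\neq 0$ existed, a suitable polynomial in $\sigma_1$ times $y_1$ would be a pin. ∎

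Relation (3.2) produces Burau representations. Let $v\in R_1$ with $\sigma_1v=-tv$, and let $D\supset\gamma$ be a $T$-disc with $s$ points, disjoint from $\boldsymbol\alpha$. Choose standard generators of $B_D$ beginning with $\sigma_\gamma$, and put $v_1=v$, $v_{i+1}=\sigma_i\sigma_{i+1}v_i$.

The first relation of (2.1) follows by conjugation. The second is (3.2), and the third follows by applying $\sigma_i$ to the second. The fourth holds because $V$ has degree $m$. We obtain a map of $B_D$-modules
$$\mathrm{Bur}_s(t)\to V,\qquad v_1\mapsto v. \tag{3.3}$$

### 3.3. Lowering the degree

**Proposition 3.6.** *Suppose that $V$ has a pin, and let $p\neq q$ be points of $T$. Then $V$ contains a nonzero $G_{K\cup\{p,q\}}$-submodule of degree at most $m-1$.*

*Proof.* Put $T'=T-\{p,q\}$. Consider a system $\boldsymbol\alpha$ of $m-1$ $T'$-arcs, an arc $\gamma$ from $p$ to $q$ disjoint from it, and a tether $\eta$ at $q$ for $(\gamma,\boldsymbol\alpha)$. Evaluate the pin at $(\sigma_\gamma,\sigma_\eta)$ and put
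$$Z(\gamma,\boldsymbol\alpha)=\pi(\sigma_\gamma,\sigma_\eta)\,V(\boldsymbol\alpha).$$
This is a nonzero subspace of $V(\gamma,\boldsymbol\alpha)$, so it is fixed by $Q(\gamma,\boldsymbol\alpha)$. By Lemma 3.3 it does not depend on $\eta$. As $\sigma_\eta^2$ acts on it by a scalar,
$$Z(\sigma_\eta^{\pm2}\gamma,\boldsymbol\alpha)=Z(\gamma,\boldsymbol\alpha). \tag{3.4}$$

Let $z\in T'$ not be an end of $\boldsymbol\alpha$, and slide $\gamma$ across $z$ along a path from $z$ to $\gamma$ which avoids $\boldsymbol\alpha$. The result is $\sigma_\eta^{\pm2}\gamma$, where $\eta$ follows the path and then runs beside $\gamma$ to $q$. By (3.4), such slides preserve $Z(\gamma,\boldsymbol\alpha)$. So we can move $\gamma$ off any embedded path which starts at $z$ and whose interior avoids $\boldsymbol\alpha$ and the marked points. To do so, we remove the intersections in order, beginning with the one nearest to $z$.

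Put $Z(\boldsymbol\alpha)=\sum_\gamma Z(\gamma,\boldsymbol\alpha)$. The sum of these spaces is $G_{K\cup\{p,q\}}$-stable, and $\#T'\ge3(m-1)+2$. It remains to check (a) and (b) of Lemma 3.2 for $T'$.

For (b), let $\beta$ be a $T'$-arc disjoint from $\boldsymbol\alpha$. Slide $\gamma$ off $\beta$. Then $\sigma_\beta$ fixes $V(\gamma,\boldsymbol\alpha)$ pointwise.

For (a), let $\delta$ be a path inside the triangle from the third vertex to the given side. Slide $\gamma$ off $\delta$, and shrink the triangle into a thin neighbourhood of the union of this side and $\delta$. Then $\gamma$ avoids the triangle, and we may choose $\eta$ avoiding it too. From $\sigma_\alpha=\sigma_{\alpha'}\sigma_{\alpha''}\sigma_{\alpha'}^{-1}$ we get
$$V(\boldsymbol\alpha)\subset V(\boldsymbol\alpha')+V(\boldsymbol\alpha'').$$
Applying $\pi(\sigma_\gamma,\sigma_\eta)$ gives (a). ∎

## 4. Degenerations of abelian schemes

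Let $A$ be an abelian scheme over $\mathrm{Poly}_n$, and put $H=H(A)$. A *twist* of a $B_n$-module is its tensor product with a character of finite order.

### 4.1. Collisions of pairs of roots

Let $\nu_\alpha$ be the logarithm of the unipotent part of $\sigma_\alpha$ on $H$. For disjoint arcs, each of $\sigma_\alpha$, $\sigma_\beta$ and $\sigma_\alpha\sigma_\beta$ is the local monodromy of a one-parameter degeneration. By Theorem 2.2 their eigenvalues are roots of unity, and $\nu_\alpha^2=\nu_\beta^2=(\nu_\alpha+\nu_\beta)^2=0$. Hence
$$\nu_\alpha\nu_\beta=0. \tag{4.1}$$

**Lemma 4.1.** *Let $1\le j\le j_n$, and let $V$ be an irreducible summand of $H_{\mathbb C}$ with $\dim V<\binom Lj$. Then a twist of $V$ has degree at most $j$, for $K=\emptyset$.*

*Proof.* Decompose $V$ into joint generalized eigenspaces $V_{\mathbf c}$ of $\sigma_1,\sigma_3,\dots,\sigma_{2L-1}$. Braids permute these $L$ half-twists arbitrarily by conjugation, so the set of tuples $\mathbf c$ which occur is stable under $S_L$.

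Multinomial coefficients decrease in the dominance order. So a tuple in which no value appears more than $L-j$ times has at least $\binom Lj$ rearrangements. Therefore each occurring $\mathbf c$ has a *dominant value*, which appears at least $L-j+1$ times.

Each generator $\sigma_i$ commutes with all but at most two of the $L$ half-twists. It therefore maps $V_{\mathbf c}$ into a sum of spaces $V_{\mathbf c'}$, where $\mathbf c'$ differs from $\mathbf c$ in at most two places. Since $(L-j-1)+(L-j+1)>L$, the dominant value is preserved. By irreducibility, it is the same number $c$ for all tuples.

Replace each $\sigma_i$ by $c^{-1}\sigma_i$. Among any $j+1$ of the $L$ half-twists, at least two are now unipotent on a given $V_{\mathbf c}$. By (4.1), the product of the corresponding $j+1$ operators $y_\alpha$ vanishes. ∎

### 4.2. Collapsing a disc

Let $D$ be a disc containing $s$ marked points. Let $O_D\subset B_n$ be the braid group of the remaining points in the complement of $D$. It commutes with $B_D$.

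**Lemma 4.2.** *Let $W_1$ and $W_2$ be irreducible representations of $B_D$ and of a subgroup $O\subset O_D$, respectively. If $W_1\otimes W_2$ is a subquotient of a twist of $H_{\mathbb C}$, then $W_1$ or $W_2$ is unitary.*

*Proof.* The twist does not affect unitarity, so we ignore it. Let $Y_1=\mathrm{Poly}_s$, and let $Y_2\subset\mathrm{Poly}_{n-s}$ be defined by $f_2(0)\ne0$. Their fundamental groups are $B_D$ and $O_D$. Pull back $A$ by
$$(f_1,f_2,\varepsilon)\longmapsto \varepsilon^{es}f_1(x/\varepsilon^e)\cdot f_2(x),\qquad\varepsilon\ne0 .$$
We work on the open subset $\Omega\subset Y_1\times Y_2\times\mathbb C$ where the two factors are coprime. It contains the whole divisor $\varepsilon=0$. Choose $e\geq 1$ so that the local monodromy is unipotent.

The nearby local system on $Y_1\times Y_2$ is the restriction of $H$ to $B_D\times O_D$. By Theorem 2.2, each complex composition factor $W_1'\otimes W_2'$ underlies a polarizable variation with at most two Hodge types.

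Restriction to slices shows that $W_1'$ and $W_2'$ underlie polarizable variations. By the uniqueness in Theorem 2.1, the structure on $W_1'\otimes W_2'$ is their tensor product, up to shift. If neither factor were unitary, it would have at least three types.

For one of these composition factors, $W_1=W_1'$ and $W_2$ is a subquotient of $W_2'|_O$. The lemma follows. ∎

Since $H$ is defined over $\mathbb Q$, the lemma also applies to all conjugates of $W_1\otimes W_2$.

### 4.3. Reduction to degree at most one

**Proposition 4.3.** *Let $n\ge46$, and let $V$ and $j$ be as in Lemma 4.1. For some $K$, a twist of $V$ contains an irreducible $G_K$-submodule $V_0$ such that either*

1. *$V_0$ has degree zero and $k\le2j$, or*
2. *$V_0$ has degree one and no pin, and $k\le2j-2$.*

*Proof.* Start from Lemma 4.1. As long as the degree is positive and there is a pin, apply Proposition 3.6 and pass to an irreducible submodule. The inequality $k+2m\le2j$ is preserved, where $m$ is the degree. Since $2j\le n/2-1$, it gives
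$$\#T\ge 2m+n/2+1\ge\max(3m+1,\ 2m+24). \tag{4.2}$$
So Proposition 3.6 is applicable at each step. We end with a module $V_0$ which has degree zero or has no pin.

Suppose that its degree $m$ is at least $2$. Take a system $\boldsymbol\alpha$ of $m$ arcs and a nonzero $v\in V_0(\boldsymbol\alpha)$ with $\sigma_{\alpha_i}v=-t_iv$ for $i=1,2$. The $t_i$ are roots of unity, and $t_i\neq 1$ by Lemma 3.5. Choose $s_i\in\{13,14\}$ with $t_i^{s_i}\ne1$.

By (4.2), there are disjoint $T$-discs $D_i\supset\alpha_i$ with $s_i$ points which avoid the other $m-2$ arcs. By (3.3), the vector $v$ generates $\mathrm{Bur}_{s_i}(t_i)$ under $B_{D_i}$. Under $B_{D_1}\times B_{D_2}$, it therefore generates a nonzero quotient of the irreducible module
$$\mathrm{Bur}_{s_1}(t_1)\otimes\mathrm{Bur}_{s_2}(t_2).$$
By Lemma 2.4(1), some conjugate of this module has two non-unitary factors. This contradicts Lemma 4.2. ∎

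## 5. Representations of degree one and Euler transforms

Fix a $T$-arc $\alpha$, and let $S_\alpha$ be its stabilizer in $G_K$. In this section $\#T\ge n/2+3\ge26$, as in case (2) of Proposition 4.3.

### 5.1. Submodules

**Lemma 5.1.** *Let $V$ be a $G_K$-module of degree one satisfying (3.2). Let $R'\subset y_\alpha V$ be $S_\alpha$-stable, and let $V'$ be the $G_K$-module it generates. Then $y_\alpha V'=R'$.*

*Proof.* Put $R'_{g\alpha}=gR'$ for $g\in G_K$. For adjacent arcs $\beta,\beta'$, relation (3.2) gives $y_{\beta'}R'_\beta=R'_{\beta'}$. For a triangle with $\beta=\sigma_{\beta'}(\beta'')$, it follows that
$$R'_\beta=\sigma_{\beta'}R'_{\beta''}\subset R'_{\beta'}+R'_{\beta''}.$$
By Lemma 3.2, $V'$ is spanned by the $R'_\beta$ with $\beta$ reduced. Such an arc is either a segment $[i,i+1]$ or lies in the first $k+2$ strips.

We may assume that $\alpha=[n-1,n]$. Then every reduced arc is equal to $\alpha$, adjacent to it, or disjoint from it. Hence $y_\alpha V'\subset R'$, and the adjacent arc gives equality. ∎

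From now on, $V_0$ is as in Proposition 4.3(2), and $R=y_\alpha V_0$. By Lemma 5.1, $R$ is irreducible under $S_\alpha$. The central element $\sigma_\alpha$ acts on $R$ by a scalar $-t$, where $t\ne1$ is a root of unity.

**Lemma 5.2.**

1. *Let $D\supset\alpha$ be a $T$-disc with $s$ points, where $t^s\ne1$. Then*
$$V_0=(\mathrm{Bur}_s(t)\otimes R)\oplus V_0^{B_D},$$
*and $O_D\cap G_K$ acts on the first summand through $R$.*
2. *A nonzero subspace $W\subset V_0$ stable under a subgroup of finite index in $G_K$ is stable under all half-twists about $T$-arcs. Not all of these act trivially on $W$.*

*Proof.* (1) The maps (3.3) embed $\mathrm{Bur}_s(t)\otimes R$ in $V_0$. The image contains $y_iV_0$ for each generator $\sigma_i$ of $B_D$, so $B_D$ acts trivially on the quotient. The full twist acts on the image by $t^s\ne1$, which gives the splitting.

(2) Take $s\in\{13,14\}$ with $t^s\neq1$. By (1), Lemma 2.4(2) and the density theorem, a subgroup of finite index in $B_D$ spans the same subalgebra of $\operatorname{End}V_0$ as $B_D$. Every $T$-arc lies in such a disc, which proves the first assertion. The second holds because the $G_K$-translates of $W$ span $V_0$. ∎

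### 5.2. Euler transforms

The cover of $\mathrm{Poly}_n$ with group $G_K$ parametrizes factorizations $f(x)=g(x)\prod_{i\in K}(x-x_i)$. Let $\mathcal L_t$ be the Kummer local system on $\mathbb C^*$. We normalize it so that $H_1(\mathbb C-g^{-1}(0),g^*\mathcal L_t)$, with its basis of regularized arcs, is $\mathrm{Bur}_{\deg g}(t)$.

Let $U$ be a representation of the pure braid group $PB_{k+1}$, viewed as a local system in the variables $((x_i)_{i\in K},x)$. Its *Euler transform* is the $G_K$-module
$$\mathcal E(U,t)=H_1\big(\mathbb C-f^{-1}(0),\ U\otimes g^*\mathcal L_t\big).$$
This is an instance of the Long–Moody construction [L].

**Proposition 5.3.** *There are a representation $U$ and a character $\chi$ of $G_K$ such that $V_0$ is a subquotient of $\mathcal E(U,t)\otimes\chi$. If the order $N$ of $t$ is at most $n/2$, then $U$ and $\chi$ have finite image.*

*Proof.* Think of $\alpha$ as a short horizontal segment centred at a point $x$, and let $F$ be the rest of $T$. Then $S_\alpha$ is the product of $\langle\sigma_\alpha\rangle$ and the fundamental group of the space of configurations $((x_i),x,F)$. Forget $F$, and record its total winding numbers about the $x_i$ and about $x$. By (3.1), this gives
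$$S_\alpha/Q(\alpha)\simeq PB_{k+1}\times\mathbb Z^k\times\mathbb Z\times\langle\sigma_\alpha\rangle. \tag{5.1}$$

This quotient acts irreducibly on $R$. The third factor is generated by $\sigma_\eta\sigma_\alpha^2\sigma_\eta$ for a tether $\eta$, and it acts by $t$ according to (2.1). The factor $\mathbb Z^k$ acts by a character. The winding numbers of the functions $g(x_i)$ extend it to a character $\chi$ of $G_K$. Let $U$ be the representation of $PB_{k+1}$ on $R\otimes\chi^{-1}$.

Put $\mathcal E=\mathcal E(U,t)$. The cycles supported in a $T$-disc $D$ form a subspace $\mathcal E_D\simeq\mathrm{Bur}_s(t)\otimes U$. The group $B_D$ acts trivially on $\mathcal E/\mathcal E_D$ and on the cycles disjoint from $D$. Hence $\mathcal E$ has degree one and satisfies (3.2), and $y_\alpha\mathcal E$ consists of the cycles supported near $\alpha$.

As a local system in $((x_i),x,F)$, this last space is the tensor product of $U$ and the pull-back of $\mathcal L_t$ by $\prod_{z\in F}(x-z)$. The element $\sigma_\alpha$ acts on it by $-t$. By (5.1), it is isomorphic to $R\otimes\chi^{-1}$ as an $S_\alpha$-module.

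Let $V'\subset(V_0\otimes\chi^{-1})\oplus\mathcal E$ be the submodule generated by the graph of this isomorphism. By Lemma 5.1, $y_\alpha V'$ is the graph itself. So $V'$ does not contain the irreducible module $V_0\otimes\chi^{-1}$. It follows that $V'$ embeds in $\mathcal E$ and surjects onto $V_0\otimes\chi^{-1}$.

Now suppose that $N\le n/2$. Take a $T$-disc $D\supset\alpha$ with $s=N+1$ points. Some point of $T$ lies outside $D$, so $O=O_D\cap G_K$ surjects onto the product of the first three factors of (5.1). In particular, $R$ is irreducible under $O$.

By (2.2), no conjugate of $\mathrm{Bur}_{N+1}(t)$ is unitary. Lemmas 5.2(1) and 4.2 show that all conjugates of $R|_O$ are unitary. By (F2) the image is finite, so $U$ and $\chi$ have finite image. ∎

## 6. Classification of abelian schemes

We can now state the main results.

**Theorem 6.1.** *Let $n\ge46$. Let $A$ be a non-isotrivial isotypic abelian scheme over $\mathrm{Poly}_n$ of relative dimension $h$, with $2h<\binom L{j_n}$. Then there are an integer $N\ge2$ and a constant rational Hodge structure $M$ of weight zero with an action of $\mathbb Q(\zeta_N)$, such that over a finite étale cover*
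$$H(A)\simeq H(J_N)\otimes_{\mathbb Q(\zeta_N)}M \tag{6.1}$$
*as variations of Hodge structure. If $N<n$, then $M$ has type $(0,0)$, and $A$ is isogenous over this cover to a power of $J_N$.*

The factor $M$ cannot be omitted when $N\ge n$. In that case the eigenspaces with $\theta=1/N$ and $\theta=1-1/N$ each have a single Hodge type. Exchanging these types gives another abelian scheme with the same rational monodromy. Compare [Fal] and [G].

**Corollary 6.2.** *Let $g\ge22$, and let $\mathcal H_g$ be the moduli space of hyperelliptic curves. Let $\Phi:\mathcal H_g\to\mathcal A_h$ be a non-constant holomorphic map of orbifolds, with $2h<\binom{g+1}{\lfloor g/2\rfloor}$. Suppose that its image contains an abelian variety with endomorphism ring $\mathbb Z$. Then $h=g$, and $\Phi(C)$ is isogenous to the Jacobian of $C$ for every $C$.*

**Theorem 6.3.** *Let $n\ge46$ and $1\le j\le j_n$. Let $A$ be any abelian scheme over $\mathrm{Poly}_n$ of relative dimension $h$, with $2h<\binom Lj$. Let $A_0$ be a geometrically simple isogeny factor of $A$ over a finite étale cover on which the roots are labelled. Then there is a set $K$ of at most $2j$ roots such that one of the following holds.*

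1. *The isomorphism class of the fibre of $A_0$ is locally constant when only the roots outside $K$ move.*
2. *Over a further finite étale cover, $H(A_0)_{\mathbb C}$ is a sum of conjugates of an irreducible subquotient of some $\mathcal E(U,t)$. Here $t\ne1$, and $-t$ is a ratio of eigenvalues of a half-twist on $H(A)$.*

*In case (2), suppose that $t$ has order at most $n/2$. Then, over a finite étale cover, $A_0$ is an isogeny factor of the Jacobian of a family of coverings of $\mathbb P^1$ branched only at the roots of $f$ and at $\infty$.*

For the proofs, put $H=H(A)$, and fix a normal subgroup $\Gamma\subset B_n$ of finite index with the following properties. It is contained in $PB_n$, its image in $GL(H)$ has connected Zariski closure, and the finitely many twisting characters of Lemma 4.1 are trivial on it.

Let $\mathcal W$ be the set of isomorphism classes of irreducible $\Gamma$-summands of $H_{\mathbb C}$. They remain irreducible and distinct when $\Gamma$ is shrunk. By Theorem 2.1, the $\operatorname{Aut}(\mathbb C)$-orbits in $\mathcal W$ decompose $H$ into rational sub-variations. Hence the summands belonging to an isotypic abelian scheme form a single orbit.

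**Lemma 6.4.** *In case (1) of Proposition 4.3, the kernel of the map $PB_n\to PB_k$ which forgets $T$ has finite image on $V_0$.*

*Proof.* As in (5.1), the quotient of $G_K$ by the half-twists about $T$-arcs is $PB_k\times\mathbb Z^k$. So the kernel acts by scalars. By Theorem 2.1, $\Gamma$ acts on $V_0$ with determinant one. Hence only finitely many scalars occur. ∎

*Proof of Theorem 6.1.* Apply Proposition 4.3, with $j=j_n$, to an irreducible summand of $H_{\mathbb C}$. Choose an irreducible $\Gamma$-submodule $W\subset V_0$. All members of $\mathcal W$ are conjugates of $W$.

Suppose that $V_0$ has degree zero. By Lemma 6.4, the point-pushing subgroup of a root in $T$ has finite image on $H$. By conjugation in $B_n$, this holds for every root. These $n$ normal subgroups generate $PB_n$, so the monodromy is finite. This contradicts non-isotriviality. Hence $V_0$ has degree one and no pin.

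The action of $B_n$ on $\mathcal W$ commutes with the transitive action of $\operatorname{Aut}(\mathbb C)$. So an element which fixes one class fixes all classes. By Lemma 5.2(2), some half-twist fixes the class of $W$. Since it normally generates $B_n$, the whole action is trivial. By Schur's lemma, the action of $\Gamma$ on $W$ extends to a projective representation of $B_n$.

We lift this representation. For a $T$-arc $\alpha$, the operator $\sigma_\alpha|_W$ is a lift. By Lemma 5.2(1) with $s\in\{13,14\}$, the rank of $y_\alpha$ on $W$ is at most $\frac1{12}\dim W$. Therefore every half-twist in $B_n$ has a unique lift whose fixed space has dimension greater than $\frac12\dim W$. These lifts are compatible with conjugation.

Any pair of disjoint or adjacent arcs can be moved to a pair of $T$-arcs. Hence the lifts satisfy the braid relations. They define an irreducible $B_n$-module $\widetilde W$ of degree at most one satisfying (3.2). By Lemma 5.2(2), its degree is exactly one. Now (3.3), applied to a disc containing all the roots, gives
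$$\widetilde W\simeq\overline{\mathrm{Bur}}_n(t).$$

On $\Gamma$, the modules $W$ and $\widetilde W$ differ by a character. Taking determinants shows that this character has finite order. After shrinking $\Gamma$, the module $H_{\mathbb C}$ is therefore a sum of conjugates of $\overline{\mathrm{Bur}}_n(t)$.

Let $N$ be the order of $t$. Shrink $\Gamma$ so that the characters in Theorem 2.3 are trivial on it. Lemma 2.4(2) gives $\operatorname{End}_\Gamma H(J_N)=\mathbb Q(\zeta_N)$. Put $M=\operatorname{Hom}_\Gamma(H(J_N),H)$. By Theorem 2.1, this is a constant Hodge structure of weight zero, and evaluation gives (6.1). If $N<n$, no summand is unitary by (2.2), so $M$ has type $(0,0)$ by (F1). ∎

*Proof of Corollary 6.2.* By Borel's theorem [Bo], $\Phi$ is algebraic. Pull back the universal family by the surjection $\mathrm{Poly}_{2g+2}\to\mathcal H_g$. The geometric generic fibre has endomorphism ring $\mathbb Z$, so Theorem 6.1 applies. By (6.1), $\mathbb Q(\zeta_N)$ embeds in its endomorphism algebra. Hence $N=2$, and simplicity gives $\dim M=1$. ∎

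*Proof of Theorem 6.3.* Shrink $\Gamma$ so that $A_0$ is defined over the corresponding cover. Then $H(A_0)_{\mathbb C}$ is a sum of conjugates of one $W\in\mathcal W$. Apply Proposition 4.3 to a $B_n$-summand $V$ in which $W$ occurs. The $B_n$-translates of $V_0$ span $V$. After replacing $V_0$ and $K$ by translates, we may assume that $W\subset V_0$.

If $V_0$ has degree zero, Lemma 6.4 shows that $A_0$ has finite monodromy along the fibres of the map forgetting $T$. This gives (1). Otherwise Proposition 5.3 applies.

To obtain (2), we check that $\chi$ has finite order for every $N$. By (5.1), its defining values are eigenvalues on $R$ of loops of a point of $T$ around a point of $K$. These loops are squares of half-twists in $B_n$, so the values are roots of unity. Finally, both $1$ and $-t$ are eigenvalues of $\sigma_\alpha$ on $V_0$. This proves (2).

Suppose that $N\le n/2$. Then $U\otimes g^*\mathcal L_t$ is trivialized by a finite Galois cover of the total space. After a finite étale base change, its fibres give a family $C$ of coverings of $\mathbb P^1$ branched only at the roots and at $\infty$. The module $W$ occurs in the homology of the punctured curves.

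By Lemma 5.2, $W$ contains $\mathrm{Bur}_{N+1}(t)$ for some $T$-disc. Hence no conjugate of $W$ is unitary. The loops around the punctures have finite monodromy, so $W$ occurs in the homology of the complete curves. Thus there is a nonzero map of rational local systems $H(A_0)\to H(\operatorname{Jac}C)$. By (F1) it preserves the Hodge structure. Since $A_0$ is simple, it is an isogeny factor of $\operatorname{Jac}C$. ∎

## 7. An example

We show that the exponent in (1.1) cannot be improved. The construction uses the spin representation of the braid group (see [J]).

**Proposition 7.1.** *For $n\ge46$, there is a non-isotrivial isotypic abelian scheme over $\mathrm{Poly}_n$ of relative dimension at most $2(n-1)2^L$ which is not of the form (6.1) over any finite étale cover.*

*Proof.* Let $e_1,\dots,e_n$ be anticommuting Hermitian involutions acting irreducibly on a space $U$ of dimension $2^L$, with entries in $\mathbb Q(i)$. Put $\zeta=e^{\pi i/4}$.

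The space $\{(f,x):f(x)\ne0\}$ has fundamental group $F_n\rtimes B_n$. The element $\sigma_i$ sends the free generators $\ell_i,\ell_{i+1}$ to $\ell_i\ell_{i+1}\ell_i^{-1},\ell_i$. The assignments
$$\ell_i\mapsto\zeta e_i,\qquad\sigma_i\mapsto\frac{1+e_ie_{i+1}}{\sqrt2}$$
satisfy the defining relations and give a unitary representation over $\mathbb Q(\zeta)$. Its image permutes the $\pm e_i$ by conjugation. The kernel of this action consists of scalars, and the determinants form a finite group. So the image is finite.

Let $V$ be the parabolic homology of $\mathbb C-f^{-1}(0)$ with coefficients in $U$. It has dimension at most $(n-1)2^L$. Since $U$ has finite image, the sum of the four conjugates of $V$ is $H(A')_{\mathbb C}$ for an abelian scheme $A'$ of relative dimension at most $2(n-1)2^L$.

For an arc $\alpha$, let $c_\alpha$ be the boundary of a small neighbourhood. Let $W_\alpha\subset V$ consist of the cycles $c_\alpha\otimes u$ with $u\in U^{c_\alpha}$. By the Picard–Lefschetz formula, $\nu_\alpha$ is a nonzero multiple of
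$$v\mapsto\sum_a\langle v,c_\alpha\otimes u_a\rangle\,c_\alpha\otimes u_a,$$
where $(u_a)$ is an orthonormal basis of $U^{c_\alpha}$.

Take $\alpha=[1,2]$. For $l\geq 3$, let $\beta_l$ be the adjacent arc from $2$ to $l$ with $c_{\beta_l}=\ell_2\ell_l$. The curves $c_\alpha=\ell_1\ell_2$ and $c_{\beta_l}$ cross twice, and
$$\langle c_\alpha\otimes u,\ c_{\beta_l}\otimes u'\rangle=\pm\big(u,(1-\ell_2^{\pm1})u'\big).$$

Under $e_1,e_2,e_l$, the space $U$ splits into planes on which these operators act by
$$\kappa\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \kappa\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad \kappa\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \kappa=\pm1 .$$
On such a plane $e_1e_2e_l=\kappa i$, and the invariant unit vectors are $u=(0,1)$ and $u'=(1,-1)/\sqrt2$. The squared absolute value of the pairing is $1\mp\kappa/\sqrt2$.

These two values are nonzero and distinct. Hence $W_\alpha\simeq U^{c_\alpha}$ has dimension $2^{L-1}$, and $\nu_{\beta_l}$ maps it onto $W_{\beta_l}$. Moreover, $\nu_\alpha\nu_{\beta_l}$ acts on it as $\lambda+\mu\,e_1e_2e_l$ with $\mu\ne0$. The elements $e_1e_2e_l$ generate a Clifford algebra on $n-2$ generators. So the operators $\nu_\alpha\nu_{\beta_l}$ act irreducibly on $W_\alpha$.

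Let $\Gamma\subset B_n$ be a normal subgroup of finite index whose image in $GL(H(A'))$ has connected Zariski closure. Decompose $V$ into irreducible $\Gamma$-modules. Each of them is stable under all $\nu_\beta$. By the irreducibility just proved, exactly one summand $W$ is not killed by $\nu_\alpha$, and it contains $W_\alpha$.

Passing along adjacent arcs, we see that $W$ contains every $W_{[i,i+1]}$. Since $\sigma_i$ preserves $W_{[i,i+1]}$, we have $\sigma_iW\cap W\neq0$, and so $\sigma_iW=W$.

The $\Gamma$-isotypic components of the conjugates of $W$ therefore span a $B_n$-stable rational sub-variation of $H(A')$. It defines an abelian scheme $A$ over $\mathrm{Poly}_n$. No conjugate of $W$ is unitary, because $\nu_\alpha\ne0$ on it. So $A$ is not isotrivial. By (F1), its geometric endomorphism algebra is the simple algebra $\operatorname{End}_\Gamma H(A)$, and thus $A$ is isotypic.

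Finally, $W$ stays irreducible under all subgroups of finite index, and $\dim W\ge2^{L-1}>n$. Every irreducible summand in (6.1) has dimension at most $n-1$. ∎
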